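\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\sg}{\mathsf g}
\newcommand{\sU}{\mathsf U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lower bounds for Furstenberg slicing]{Lower bounds for Furstenberg slicing and simultaneous digit expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

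\begin{abstract}
The slicing theorems of Shmerkin, Wu and Corso--Shmerkin bound from above the dimension of the set of numbers whose expansions in several multiplicatively independent bases are all restricted. We prove the matching lower bound on every slice, provided the restrictions may fail on a set of digits of density zero. Precisely, the sets of generic points of ergodic measures in independent bases always intersect in such a way that their codimensions add. The same law holds for integers. In particular, there are $N^{0.0259\ldots+o(1)}$ integers $n<N$ for which the $\{3,5,7\}$-part of $\binom{2n}{n}$ is $N^{o(1)}$. This is an asymptotic form of Graham's conjecture, of which a version was known for large primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The setup: expansions in independent bases}

For an integer $p\ge2$, let $T_p$ be the map $y\mapsto py$ of $\T=\R/\Z$. Throughout, $d\ge2$ and $p_1,\dots,p_d\ge 2$ are integers such that $\log p_i/\log p_j\notin\Q$ whenever $i\neq j$.

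Furstenberg~\cite{Fur} proposed that restrictions on the digits of a number in such bases should interact no more than chance dictates. One half of this principle is now a theorem. If $A_i\subset\T$ is closed, $T_{p_i}(A_i)\subset A_i$, and $g_1,\dots,g_d$ are non-constant affine functions, then
\begin{equation}\label{eq:furst}
\hdim\{x\in\R: g_i(x)\in A_i\text{ for all }i\}\le\max\Big\{1-\sum_{i=1}^d(1-\hdim A_i),\,0\Big\}.
\end{equation}
For $d=2$ this is due to Shmerkin~\cite{Shm19} and Wu~\cite{Wu}. Corso and Shmerkin~\cite{CS} proved it for all $d$, and for slices of $A_1\times\dots\times A_d$ by planes of any dimension. Shmerkin and Usuki~\cite{SU} have since obtained slicing bounds for non-homogeneous self-similar sets.

This article is about the other half: when the right-hand side of \eqref{eq:furst} is positive, the intersection should be as large as predicted. The Marstrand--Mattila theorems~\cite{Mat} give this for many slices in a typical direction. Jin and Sahlsten~\cite{JS} give it for almost every slice in each non-coordinate direction, for a class of non-homogeneous sets. The arithmetic questions, however, concern one prescribed slice, usually $g_1(x)=\dots=g_d(x)=x$, and almost sure statements say nothing about it.

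For a prescribed slice, equality in \eqref{eq:furst} can fail. In large bases there are invariant sets $A_1,A_2\subset[0,1/4]$ of dimension close to $1$, and no $x$ satisfies both $x\in A_1$ and $x+1/2\in A_2$. We show that every obstruction disappears once a set of digits of density zero is disregarded. The natural language for this is that of generic points.

\begin{defn}[Generic points and codimension]
For $y\in\T$ and $a\ge1$, let $E_{p,a}(y)=\frac1a\sum_{j=0}^{a-1}\delta_{T_p^jy}$. Given a $T_p$-invariant ergodic probability measure $\mu$, the point $y$ is \emph{generic} for $\mu$ if $E_{p,a}(y)\to\mu$ weakly. We put $\dim\mu=h(\mu)/\log p$, where $h$ denotes entropy; by~\cite{Bow}, this is the Hausdorff dimension of the set of generic points. If $\mu_i$ is ergodic for $T_{p_i}$, the \emph{total codimension} of $\mu_1,\dots,\mu_d$ is
\[
\kappa=\sum_{i=1}^d(1-\dim\mu_i).
\]
\end{defn}

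\begin{defn}[Transversal maps]
Let $1\le m<d$. Vectors $v_1,\dots,v_d\in\R^m$ are in \emph{general position} if any $m$ of them are linearly independent. A $C^1$ map $g=(g_1,\dots,g_d)$ from an open subset of $\R^m$ to $\R^d$ is \emph{transversal} if $\nabla g_1(x),\dots,\nabla g_d(x)$ are in general position for every $x$.
\end{defn}

For $m=1$ this only asks that the derivatives do not vanish. For affine $g$ it is the condition imposed on the slicing plane in \cite[Theorem 1.15]{CS}.

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $\mu_i$ be an ergodic $T_{p_i}$-invariant probability measure for $1\le i\le d$, and let $\kappa$ be the total codimension. Let $\Omega\subset\R^m$ be open and non-empty, and let $g\colon\Omega\to\R^d$ be transversal. Then
\[
\hdim\{x\in\Omega:\ g_i(x)\text{ is generic for $\mu_i$ for all }i\}=\max\{m-\kappa,0\}.
\]
\end{thm}

The empty set is given dimension zero. The upper bound follows readily from~\cite{CS}, and the content of the theorem is the lower bound. For $g_i(x)=x$, and all but one of the $\mu_i$ equal to Lebesgue measure, the lower bound follows from the theorems of Host~\cite{Hos} and Hochman--Shmerkin~\cite{HS} on normal numbers. We know of no earlier result that gives it when two of the measures are singular.

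Bernoulli measures give a version of the Besicovitch--Eggleston formula~\cite{Egg} for several bases. We write $H(\pi)$ for the entropy of a probability vector $\pi$.

\begin{cor}\label{cor:freq}
Let $\pi_i$ be a probability vector on $\{0,\dots,p_i-1\}$. Let $F$ be the set of $x\in[0,1)$ whose digits in base $p_i$ have limiting frequencies $\pi_i$, for all $i$. Then
\[
\hdim F\ge1-\sum_{i=1}^d\Big(1-\frac{H(\pi_i)}{\log p_i}\Big),
\]
with equality if $\sum_i\log_{p_i}(p_i\|\pi_i\|_\infty)\le1$.
\end{cor}

The proof also shows that \eqref{eq:furst} is sharp for closed sets, on all slices at once.

\begin{cor}\label{cor:closed}
Let $s_1,\dots,s_d\in(0,1)$ satisfy $\sum_i(1-s_i)<1$, and let $\eps>0$ and $R\ge1$. There are closed $T_{p_i}$-invariant sets $A_i$ with $\hdim A_i\le s_i$ such that
\[
\hdim\{x\in[0,1]:g_i(x)\in A_i\text{ for all }i\}\ge1-\sum_{i=1}^d(1-s_i)-\eps
\]
for all affine functions $g_i$ with $1/R\le|g_i'|\le R$.
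\end{cor}

\subsection{Integers with restricted digits}

Our estimates hold at finite scales and are uniform in the slice, so they also count integers. For $0\le n<N$ and $A=\lceil\log_pN\rceil$, let
\[
E_p(n;N)=\frac1A\sum_{j=1}^A\delta_{\{n/p^j\}},
\]
where $\{\cdot\}$ is the fractional part. This measure records the frequencies of blocks in the base $p$ expansion of $n$. Let $\rho$ be the Wasserstein distance on probability measures on $\T$.

\begin{thm}\label{thm:integers}
Let $\mu_i$ be ergodic for $T_{p_i}$, with total codimension $\kappa<1$. Let $\mathcal N(N,\delta)$ be the number of integers $0\le n<N$ such that $\rho(E_{p_i}(n;N),\mu_i)<\delta$ for all $i$. For every $\delta>0$,
\[
\mathcal N(N,\delta)\ge N^{1-\kappa-o(1)}\qquad\text{as }N\to\infty.
\]
Conversely, for every $\eps>0$ there is $\delta>0$ such that $\mathcal N(N,\delta)\le N^{1-\kappa+\eps}$ for large $N$.
\end{thm}

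An odd prime $p$ fails to divide $\binom{2n}n$ exactly when all digits of $n$ in base $p$ are less than $p/2$. Erd\H os, Graham, Ruzsa and Straus~\cite{EGRS} showed that any two odd primes are avoided by infinitely many $\binom{2n}n$. Graham asked whether the same is true of $3,5,7$. The heuristic count of such $n<N$ is $N^{0.0259\ldots}$, see~\cite{Pom}, so these primes lie barely on the right side of the threshold; for the link with fractal projections, see~\cite{Yu}.

For a set $S$ of primes, let $[x]_S$ be the largest divisor of $x$ composed of primes in $S$. Croot, Mousavi and Schmidt~\cite{CMS} found infinitely many $n$ with $[\binom{2n}n]_S\le n^\eps$ when the primes in $S$ are large in terms of $|S|$ and $\eps$. Bloom and Croot~\cite{BC} removed the dependence on $\eps$, still for large primes. We reach the full heuristic range and obtain the heuristic exponent.

\begin{cor}\label{cor:graham}
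Let $S=\{p_1,\dots,p_d\}$ be a set of odd primes with
\[
\kappa:=\sum_{p\in S}\log_p\frac{2p}{p+1}<1.
\]
If $\eps(N)\to0$ slowly enough, then
\[
\Big|\Big\{0\le n<N:\ \Big[\binom{2n}{n}\Big]_S\le N^{\eps(N)}\Big\}\Big|=N^{1-\kappa+o(1)}.
\]
In particular, $[\binom{2n}n]_S=n^{o(1)}$ along an infinite sequence of $n$. This applies to $S=\{3,5,7\}$, for which $1-\kappa=0.0259\ldots$
\end{cor}

Let $\sigma_p(n)$ be the sum of the digits of $n$ in base $p$. The typical sizes of $\sigma_2$ and $\sigma_3$ are different. Integers with $\sigma_2(n)\sim\sigma_3(n)$ were constructed in~\cite{BST}, and integers with $\sigma_2(n)=\sigma_3(n)$ in~\cite{Spi}. We determine the growth exponent of the first family.

\begin{cor}\label{cor:sums}
If $\eps(N)\to0$ slowly enough, then the number of $n<N$ with $|\sigma_2(n)-\sigma_3(n)|\le\eps(N)\log N$ is $N^{c+o(1)}$, where
\[
c=\min_{\theta\in\R}\big(\log_2(1+e^\theta)+\log_3(1+e^{-\theta}+e^{-2\theta})-1\big)=0.981\ldots
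\]
\end{cor}

\begin{rmk}
We do not prove Graham's conjecture itself, which asks for $[\binom{2n}n]_{\{3,5,7\}}=1$. The method gives no rate for $\eps(N)$, because the bound we take from~\cite{CS} has none.
\end{rmk}

\subsection{Overview of the argument}

We first replace the restrictions on digits by positive weights. Let $W_n(x)$ be the product of the weights of all the digits of $g_1(x),\dots,g_d(x)$ down to scale $2^{-n}$, normalized so that independence would give $\int W_n=1$. If no weight is too large, then~\cite{CS} gives $\int W_n\le2^{o(n)}$ on every affine slice. Our central result, Theorem~\ref{thm:weights}, is the reverse inequality. Everything else follows by letting the weights of the unwanted digits tend to zero.

Let $2^{-\beta n}$ be the rate of decay of $\int W_n$ on the worst slice. The exponent $\beta$ is continuous in the weights and vanishes for constant weights. We prove that it cannot be small and positive. It therefore vanishes along the whole segment from the constant weights to the given ones.

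To see why there is such a gap, fix a large $\ell$ and zoom into a slice by a factor $2^\ell$ at a time, choosing each subcube at random according to its weight. This is a chain of the kind introduced by Furstenberg~\cite{Fur}. Each step shows us a new slice, and costs at most about $2^{-\beta\ell}$. Two facts are then played against each other.

First, slices that cost more than $2^{-2\beta\ell/3}$ are rare. In most directions they have measure at most $2^{-c\ell}$, with $c$ independent of $\beta$. This is an $L^2$ estimate. We prove it by splitting off a sparse set of digits to provide Fourier decay, as in~\cite{Shm14}, and counting large Fourier coefficients in the manner of Erd\H os, Kahane and Kaufman~\cite{Kau}.

Second, the chain cannot seek out rare slices. We apply the upper bound of~\cite{CS} to measures from which long periodic blocks of digits have been deleted. This shows that, along any slice, the digits in those blocks are distributed no more unevenly than independent digits, up to a factor $2^{o(n)}$. The chain distorts probabilities by a further factor of only about $2^{\beta n}$.

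If $\beta$ is small compared with $c$, most steps of the chain are thus cheap. The worst slice then decays at a rate below $0.9\beta$, which forces $\beta=0$.

\subsection{Notation and conventions}

We set $k=d-m$ and $\N=\{0,1,\dots\}$. Logarithms without a subscript, and entropies, are to base $2$. We write $A\ll B$ for $A\le CB$, and $A\asymp B$ if also $B\ll A$. Both cardinality and Lebesgue measure are denoted by $|\cdot|$, and $\langle\zeta\rangle=1+|\zeta|$. A \emph{cube of level $t$} is a half-open dyadic cube $Q=x_Q+2^{-t}[0,1)^m$.

Real numbers are reduced modulo $1$ whenever they are treated as points of $\T=[0,1)$. The digit of $y\in\T$ in \emph{position} $a\in\N$, in base $p$, is $\lfloor pT_p^ay\rfloor$. The intervals of \emph{generation} $a$ are those on which the first $a$ digits are constant.

\section{Preliminaries}

\subsection{Weights and patches}

A \emph{weight} in base $p$ is a function $w\colon\{0,\dots,p-1\}\to(0,\infty)$ with average $1$. Let $w^{(a)}(y)$ be the product of the weights of the first $a$ digits of $y$. Let $\mu_w$ be the Bernoulli measure whose digits have law $w/p$, so that $\mu_w(I)=\int_Iw^{(a)}$ for each interval $I$ of generation $a$. We call $w$ \emph{balanced} if $w(0)=w(p-1)$.

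\begin{lem}\label{lem:dist}
Let $w$ be balanced. If $\dist(y,y')\le Cp^{-a}$ in $\T$ and $|a-a'|\le C$, then $w^{(a)}(y)\asymp w^{(a')}(y')$, with constants depending only on $w$ and $C$.
\end{lem}
\begin{proof}
Two adjacent intervals of generation $a$ have a common prefix, followed by $c,p-1,\dots,p-1$ and $c+1,0,\dots,0$ respectively, or else their digits are all $p-1$ and all $0$. The values of $w^{(a)}$ on them thus differ by a factor of at most $\max w/\min w$. The lemma follows by iterating this boundedly many times.
\end{proof}

A tuple $w=(w_1,\dots,w_d)$ of weights in the bases $p_i$ is \emph{supercritical} if
\[
\sum_{i=1}^d\log_{p_i}\|w_i\|_\infty<m.
\]
Equivalently, the numbers $s_i=1-\log_{p_i}\|w_i\|_\infty$ satisfy $\sum_is_i>k$.

Fix a compact set $\sU$ of $d$-tuples of unit vectors in $\R^m$ in general position. For $u\in\sU$ and $\alpha\in\R^d$, let $V_{u,\alpha}$ be the $d\times m$ matrix with rows $p_i^{-\alpha_i}u_i$.

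\begin{defn}[Patches]
A \emph{patch} is an affine map $\sg(x)=z+V_{u,\alpha}x$ with $u\in\sU$, $\alpha\in[0,1)^d$ and $z\in\R^d$. For $n\in\N$ we put
\[
a_i(n)=\Big\lfloor\alpha_i+\frac n{\log p_i}\Big\rfloor,\qquad W^\sg_n(x)=\prod_{i=1}^dw_i^{(a_i(n))}(\sg_i(x)),\qquad Z_n(\sg)=\int_{[0,1)^m}W_n^\sg .
\]
A \emph{box of generation $n$} is a product of intervals of generation $a_i(n)$ in base $p_i$. Its sides are $\asymp2^{-n}$.
\end{defn}

Patches are closed under zooming. Let $\omega=(1/\log p_i)_{i}$, and let $Q\subset[0,1)^m$ be a cube of level $t$. Then
\[
\sg^Q_i(x)=p_i^{a_i(t)}\sg_i(x_Q+2^{-t}x)
\]
defines a patch $\sg^Q$, with the same $u$ and with $\alpha$ replaced by $\alpha+t\omega$ modulo $1$. Moreover,
\begin{equation}\label{eq:cocycle}
W^\sg_{t+n}(x_Q+2^{-t}x)=W_t^\sg(x_Q+2^{-t}x)\,W_n^{\sg^Q}(x).
\end{equation}
If the weights are balanced, Lemma~\ref{lem:dist} shows that $W_t^\sg$ varies by a bounded factor on each cube of level $t$.

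\subsection{The upper bound of Corso and Shmerkin}

The following theorem is the only deep result that we use.

\begin{thm}[Corso--Shmerkin]\label{thm:CS}
Let $P_1,\dots,P_d\ge2$ be pairwise multiplicatively independent integers. Let $\nu_i$ be a non-atomic Bernoulli measure on $[0,1]$ in base $P_i$, all of whose digit probabilities are at most $P_i^{-s_i}$, where $\sum_is_i>k$. Let $\mathcal V$ be a compact set of $d\times m$ matrices whose rows are in general position. For every $\eps>0$ there is $C$ such that
\[
(\nu_1\times\dots\times\nu_d)\{y:\dist(y,z+V\R^m)\le\delta\}\le C\delta^{k-\eps}
\]
for all $V\in\mathcal V$, $z\in\R^d$ and $\delta>0$.
\end{thm}

Here is how to read this off from~\cite{CS}. Each $\nu_i$ is exponentially separated, and its $L^q$-dimensions are at least $s_i$. A non-zero vector orthogonal to $V\R^m$ has at most $k-1$ zero coordinates. By \cite[Theorem 5.4]{CS}, the projection of the product along $V\R^m$ has $L^q$-dimension $k$ for all $q>1$. By \cite[Proposition 3.2]{CS} and compactness, the bound on its $L^q$ norms is uniform in $V$. Taking $q$ large gives the statement, as in \cite[\S6.2]{CS}.

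\subsection{Deleting digits}

Let $w$ be supercritical and $\mu=\mu_{w_1}\times\dots\times\mu_{w_d}$. Fix an integer $K\ge2$ such that
\begin{equation}\label{eq:K}
(1-1/K)\sum_is_i>k.
\end{equation}
Let $S_1,\dots,S_d\subset\N$ be periodic sets of density at most $1/K$. Write a random point of $[0,1]^d$ with law $\mu$ as $Y'+Y''$, where $Y''_i$ keeps the digits in the positions $S_i$ and $Y_i'$ keeps the others. Then $Y'$ and $Y''$ are independent.

If $S_i$ has period $M_i$, then $Y_i'$ has a Bernoulli law in base $P_i=p_i^{M_i}$, with digit probabilities at most $P_i^{-(1-1/K)s_i}$. Theorem~\ref{thm:CS} therefore applies to the law $\mu'$ of $Y'$. A bounded piece of a plane in $\T^d$ lifts to boundedly many planes meeting $[0,1]^d$. So, regarding $\mu'$ as a measure on $\T^d$, we have for all $R\ge 1$ and $\eps>0$
\begin{equation}\label{eq:gapfrost}
\mu'\big\{y\in\T^d:\dist\big(y,z+V_{u,\alpha}[-1,1]^m\big)\le\delta\big\}\ll\delta^{k-\eps},
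\end{equation}
uniformly in $u\in\sU$, $\alpha\in[-R,R]^d$ and $z$.

\begin{lem}\label{lem:delete}
Let $S_i$ be as above and $\eps>0$. There is $C$ such that the following holds for every patch $\sg$ and every $n$. If membership in a set $\mathcal A\subset\T^d$ depends only on the digits in the positions $S_i\cap[0,a_i(n))$, $1\le i\le d$, then
\[
\int_{[0,1)^m}\mathbf 1_{\mathcal A}(\sg(x))\,W_n^\sg(x)\,dx\le C2^{\eps n}\mu(\mathcal A).
\]
In particular, $\sup_\sg Z_n(\sg)\le2^{o(n)}$.
\end{lem}
\begin{proof}
Let $B$ be a box of generation $n$. The set of $x\in[0,1)^m$ with $\sg(x)\in B$ has measure $\ll2^{-mn}$, and on it $W_n^\sg\asymp2^{dn}\mu(B)$. The integral is therefore $\ll2^{kn}\mu(\mathcal A\cap X)$, where $X$ is an $O(2^{-n})$-neighbourhood of $\sg([0,1)^m)$ in $\T^d$. Whether $Y'+Y''$ lies in $\mathcal A$ is decided by $Y''$. Given $Y''$, the probability that $Y'\in X-Y''$ is $\ll2^{-(k-\eps)n}$, by \eqref{eq:gapfrost}. For the last claim, take $\mathcal A=\T^d$.
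\end{proof}

\section{A gap theorem and the lower bound for weighted slices}

This section proves the following statement, from which all our lower bounds will be deduced.

\begin{thm}\label{thm:weights}
Let $w$ be a supercritical tuple of balanced weights. Then $\frac1n\log Z_n(\sg)\to0$ as $n\to\infty$, uniformly over all patches $\sg$.
\end{thm}

Until \S\ref{ss:conclusion} we fix such a tuple $w$, with $\mu$ and $K$ as above. Implicit constants may depend on the bases, on $w$, $K$ and $\sU$, but not on the scale parameters.

\subsection{The exponent of the worst slice}

Let $\underline Z_n=\inf_\sg Z_n(\sg)$. By \eqref{eq:cocycle} and Lemma~\ref{lem:dist}, $\underline Z_{t+n}\gg\underline Z_t\,\underline Z_n$. Hence the limit
\[
\beta=\beta(w)=\lim_{n\to\infty}-\frac1n\log\underline Z_n
\]
exists. It is finite because the weights are positive, and non-negative because the average of $Z_n$ over $z\in\T^d$ is $1$. By Lemma~\ref{lem:delete}, our task is to show that $\beta=0$.

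\begin{prop}[Gap theorem]\label{prop:gap}
There is $\beta_0>0$, depending only on the bases, on $K$ and on a lower bound for the weights, such that $\beta\le\beta_0$ implies $\beta=0$.
\end{prop}

\subsection{Fourier decay on average}

The directions met while zooming are governed by the rotation by $\omega$ on $\T^d$. This rotation is not known to be minimal, and we only use one line inside its orbit closure. Let $G$ be the closure of $\Z\omega$ in $\T^d$, and let $\mathfrak g\subset\R^d$ be its Lie algebra.

\begin{lem}\label{lem:eta}
There is $\eta\in\mathfrak g$ such that the numbers $\eta_i\log p_i$ are distinct.
\end{lem}
\begin{proof}
Otherwise there are $i\ne j$ with $\eta_i\log p_i=\eta_j\log p_j$ for all $\eta\in\mathfrak g$. Since $\mathfrak g$ is spanned by rational vectors, this forces $\eta_i=\eta_j=0$ on $\mathfrak g$. The projection of $G$ to these two coordinates is then finite. So $\omega_i$ and $\omega_j$ are rational, which contradicts multiplicative independence.
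\end{proof}

Fix such an $\eta$. Fix also a smooth probability density $\varphi$ on $\R^d$, with $\varphi(0)>0$ and with support so small that $|\widehat\varphi|\ge1/2$ on the unit ball. Put $\varphi_n(y)=2^{dn}\varphi(2^ny)$.

\begin{lem}\label{lem:L2}
There is $\gamma\in(0,1)$, depending only on the bases, on $K$ and on a lower bound for the weights, with the following property. For each $R\ge1$, uniformly in $u\in\sU$, $\alpha\in[-R,R]^d$ and $j\ge1$,
\[
\int_0^1\sum_{\substack{\xi\in\Z^d\\2^{j-1}\le|\xi|<2^j}}|\widehat\mu(\xi)|^2\,\big\langle V^{\mathsf T}_{u,\alpha+\tau\eta}\,\xi\big\rangle^{-m-1}\,d\tau\ll_R2^{-\gamma j}.
\]
\end{lem}
\begin{proof}
Take $S_i=K\N$, and let $\mu'$ and $\mu''$ be the laws of $Y'$ and $Y''$. Then $\widehat\mu=\widehat{\mu'}\,\widehat{\mu''}$.

\emph{Step 1: $\widehat{\mu''}$ is rarely large.} Consider one coordinate, with base $p$, and put $P=p^K$. Let $\phi$ be the Fourier transform of the law of one digit. The corresponding factor of $\widehat{\mu''}$ is $\prod_{b\ge0}\phi(\xi/(pP^b))$. Set
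\[
\Lambda_q=\sup_{\theta\in\R}\sum_{c=0}^{P-1}|\phi(\theta+c/P)|^q .
\]
At most one of the points $\theta+c/P$ is at distance less than $1/(2P)$ from $\Z$. All digits have positive probability, so $|\phi|$ is bounded away from $1$ at the other points. Hence $\Lambda_q\to1$ as $q\to\infty$, at a rate that depends only on $P$ and on the lower bound for the weight.

Adding a multiple of $pP^{b-1}$ to $\xi$ does not change the factors of index less than $b$, and shifts the argument of the factor of index $b$ by a multiple of $1/P$. By induction on $B$,
\[
\sum_{0\le\xi<pP^B}\ \prod_{b=0}^B\big|\phi(\xi/(pP^b))\big|^q\le p\Lambda_q^B .
\]
Multiplying over the coordinates, we can fix $q\ge 1$ such that $\sum_{|\xi|<2^j}|\widehat{\mu''}(\xi)|^q\ll2^{j/(8d)}$. Put $\gamma=1/(8dq)$. Then the set
\[
\Xi=\{\xi\in\Z^d:\ 2^{j-1}\le|\xi|<2^j,\ |\widehat{\mu''}(\xi)|>2^{-\gamma j}\}
\]
has $\ll2^{j/(4d)}$ elements.

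\emph{Step 2: frequencies in $\Xi$.} Fix $\xi\in\Xi$, and choose $i_0$ with $|\xi_{i_0}|$ maximal. The function
\[
f(\tau)=u_{i_0}\cdot V^{\mathsf T}_{u,\alpha+\tau\eta}\,\xi=\sum_{i=1}^d\xi_i\,p_i^{-\alpha_i}(u_{i_0}\cdot u_i)\,p_i^{-\tau\eta_i}
\]
is a combination of $d$ fixed, distinct real exponentials, and one of its coefficients has size $\gg2^j$. Hence $\sup_{[0,1]}|f|\gg2^j$. The Tur\'an--Nazarov inequality~\cite{Naz} states that $\sup_{[0,1]}|f|\ll|X|^{-(d-1)}\sup_X|f|$ for measurable $X\subset[0,1]$. Therefore $|f|\le2^{j/2}$ only on a set of measure $\ll2^{-j/(2d)}$. Each $\xi\in\Xi$ thus contributes $\ll2^{-j/(2d)}$ to the integral, and all of $\Xi$ contributes $\ll2^{-j/(4d)}\le 2^{-\gamma j}$.

\emph{Step 3: the other frequencies.} Fix $V=V_{u,\alpha+\tau\eta}$. Let $\psi$ be a smooth probability density on $\R^m$, supported in $[-1,1]^m$, with $|\widehat\psi|\ge1/2$ on $[-1,1]^m$. For $b\in\Z^m$ consider the function on $\T^d$ given by
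\[
\Phi_b(z)=\int\psi(x)e^{-2\pi i\,b\cdot x}(\mu'*\varphi_j)(z+Vx)\,dx .
\]
For each $y$ we have $\int\psi(x)\varphi_j(z+Vx-y)\,dx\ll2^{kj}$, and this integral vanishes unless $y$ is within $O(2^{-j})$ of $z+V[-1,1]^m$. So \eqref{eq:gapfrost} gives $|\Phi_b|\ll2^{\gamma j/2}$. The Fourier coefficients of $\Phi_b$ are $\widehat{\mu'}(\xi)\widehat\varphi(2^{-j}\xi)\widehat\psi(b-V^{\mathsf T}\xi)$. By Parseval's identity, the sum of $|\widehat{\mu'}(\xi)|^2$ over those $|\xi|<2^j$ with $V^{\mathsf T}\xi\in b+[-1,1]^m$ is $\ll2^{\gamma j}$. Summing over $b$ gives
\[
\sum_{|\xi|<2^j}|\widehat{\mu'}(\xi)|^2\langle V^{\mathsf T}\xi\rangle^{-m-1}\ll2^{\gamma j}.
\]
Since $|\widehat{\mu''}|^2\le2^{-2\gamma j}$ at the frequencies not in $\Xi$, they contribute $\ll2^{-\gamma j}$.
\end{proof}

For an even integer $\ell$, define
\[
\Psi_\ell(u,\alpha)=\sum_{\xi\in\Z^d}|\widehat\mu(\xi)|^2\,\big|\widehat\varphi(2^{-\ell}\xi)-\widehat\varphi(2^{-\ell/2}\xi)\big|^2\,\langle V_{u,\alpha}^{\mathsf T}\,\xi\rangle^{-m-1}.
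\]
This is a continuous function on $\sU\times\R^d$. We call $(u,\alpha)\in\sU\times[0,1)^d$ \emph{regular} if $\Psi_\ell(u,\alpha)\le2^{-\gamma\ell/8}$.

\begin{lem}\label{lem:regular}
Let $\ell$ be large, and let $J$ be large in terms of $\ell$. For every $(u,\alpha)$, the pair $(u,\alpha+j\ell\omega\bmod1)$ is regular for all but at most $J/20$ values of $0\le j<J$.
\end{lem}
\begin{proof}
The middle factor in the definition of $\Psi_\ell$ is $\ll(2^{-\ell/2}|\xi|)^{\gamma/2}$. Lemma~\ref{lem:L2} then gives
\begin{equation}\label{eq:Psi}
\int_0^1\Psi_\ell(u,\alpha+\tau\eta)\,d\tau\ll2^{-\gamma\ell/4},
\end{equation}
uniformly for $\alpha$ in a bounded set. Multiply $\Psi_\ell$ by a fixed continuous, compactly supported function of $\alpha$ with values in $[0,1]$, equal to $1$ on $[0,1]^d$, and periodize in $\alpha$. We obtain a continuous function $\widetilde\Psi$ on $\sU\times\T^d$ that dominates $\Psi_\ell$ on $\sU\times[0,1)^d$ and still satisfies \eqref{eq:Psi}.

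Let $G_\ell$ be the closure of $\Z\ell\omega$. It has finite index in $G$, so it contains $\R\eta$ modulo $1$. As $J\to\infty$, the averages $\frac1J\sum_{j<J}\widetilde\Psi(u,\alpha+j\ell\omega)$ converge, uniformly in $(u,\alpha)$, to
\[
\int_{G_\ell}\widetilde\Psi(u,\alpha+h)\,dh=\int_{G_\ell}\int_0^1\widetilde\Psi(u,\alpha+h+\tau\eta)\,d\tau\,dh\ll2^{-\gamma\ell/4}.
\]
By Markov's inequality, the proportion of irregular $j$ is eventually $\ll2^{-\gamma\ell/8}$.
\end{proof}

\subsection{Bad patches are rare}

Call a patch $\sg$ \emph{bad} if $Z_\ell(\sg)<2^{-2\beta\ell/3}$.

\begin{lem}\label{lem:bad}
Suppose that $0<\beta\le\gamma/100$, and let $\ell$ be a large even integer. For every regular $(u,\alpha)$ there is a union $\mathcal B(u,\alpha)\subset\T^d$ of boxes of generation $\ell$ such that
\[
\mu(\mathcal B(u,\alpha))\le2^{-\gamma\ell/10},
\]
and such that $\sg([0,1)^m)\subset\mathcal B(u,\alpha)$ for every bad patch $\sg(x)=z+V_{u,\alpha}x$.
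\end{lem}
\begin{proof}
Write $V=V_{u,\alpha}$, and regard $Z_n$ as a function of $z\in\T^d$. Let $\mathcal B$ be the union of all boxes of generation $\ell$ that meet the image of $[0,1)^m$ under a bad patch with linear part $V$. We have to bound $\mu(\mathcal B)$.

Fix a smooth function $0\le\chi\le1$, supported in $(0,1)^m$ and equal to $1$ on $[1/4,1/2]^m$. Put
\[
F_n(z)=\int\chi(x)(\mu*\varphi_n)(z+Vx)\,dx .
\]
By Lemma~\ref{lem:dist}, $\mu*\varphi_n(y)\asymp\prod_iw_i^{(a_i(n))}(y_i)$. Together with \eqref{eq:cocycle}, this gives
\begin{equation}\label{eq:F}
\underline Z_{n-2}\ll F_n(z)\ll Z_n(z).
\end{equation}
Let $D=F_\ell-F_{\ell/2}$ and $D^*(z)=\sup_{x\in[-1,1]^m}|D(z+Vx)|$. Apply the Sobolev inequality in the variable $x$, with $m$ derivatives, and integrate in $z$. Since $\widehat\chi$ decays rapidly, we get
\begin{equation}\label{eq:Dstar}
\int_{\T^d}(D^*)^2\ll\sum_\xi|\widehat D(\xi)|^2\langle V^{\mathsf T}\xi\rangle^{2m}\ll\Psi_\ell(u,\alpha)\le2^{-\gamma\ell/8}.
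\end{equation}

Suppose that $z+Vx\in\mathcal B$ for some $x\in[0,1)^m$. Then there is $x'\in[-1,1]^m$ such that $z'=z+Vx'$ is within $O(2^{-\ell})$ of the constant term of a bad patch. By Lemma~\ref{lem:dist} and \eqref{eq:F},
\[
F_\ell(z')\ll2^{-2\beta\ell/3},\qquad F_{\ell/2}(z')\ge2^{-\beta\ell/2-o(\ell)} .
\]
As $\beta>0$ and $\ell$ is large, it follows that $D^*(z)\ge2^{-\beta\ell}$.

Let $y\mapsto\mathbf w(y)=\prod_iw_i^{(a_i(\ell))}(y_i)$. By translation invariance of Lebesgue measure,
\[
\mu(\mathcal B)=\int_{\T^d}\int_{[0,1)^m}(\mathbf 1_{\mathcal B}\mathbf w)(z+Vx)\,dx\,dz\le\big|\{D^*\ge2^{-\beta\ell}\}\big|\cdot\sup_zZ_\ell(z).
\]
By \eqref{eq:Dstar} and Lemma~\ref{lem:delete}, this is at most $2^{2\beta\ell-\gamma\ell/8+o(\ell)}\le2^{-\gamma\ell/10}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

Put $\beta_0=\gamma(2K)^{-d}/300$, and suppose that $0<\beta\le\beta_0$. Let $\ell$ be a large even integer, such that Lemmas~\ref{lem:regular} and~\ref{lem:bad} apply and
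\begin{equation}\label{eq:worst}
\underline Z_\ell\ge2^{-1.01\beta\ell}.
\end{equation}
Let $J$ be large in terms of $\ell$, let $n=J\ell$, and let $\sg$ be any patch. All estimates below are uniform in $\sg$.

\subsubsection{A random chain of cubes}
We choose random cubes $[0,1)^m=Q_0\supset Q_1\supset\dots\supset Q_J$, with $Q_j$ of level $j\ell$. Write $\sg^{(j)}=\sg^{Q_j}$. Given $Q_j$, and a cube $Q'\subset[0,1)^m$ of level $\ell$, we let $Q_{j+1}=x_{Q_j}+2^{-j\ell}Q'$ with probability
\[
\frac1{Z_\ell(\sg^{(j)})}\int_{Q'}W_\ell^{\sg^{(j)}} .
\]
The cube $Q_J$ determines the whole chain. By \eqref{eq:cocycle} and Lemma~\ref{lem:dist}, there is $C_0$, independent of $\ell$ and $J$, such that for every value $Q$ of $Q_J$,
\begin{equation}\label{eq:chain}
C_0^{-J}\int_QW_n^\sg\le\bP(Q_J=Q)\prod_{j<J}Z_\ell(\sg^{(j)})\le C_0^J\int_QW^\sg_n .
\end{equation}
The linear part of $\sg^{(j)}$ is not random: it corresponds to the pair $(u,\alpha+j\ell\omega\bmod 1)$. Call $j$ regular if this pair is regular, and in that case let $\mathcal B_j$ be the set given by Lemma~\ref{lem:bad}.

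\subsubsection{The chain rarely meets bad patches}
Let $I\subset\{0,\dots,J-1\}$ be a set of at least $J/10$ regular indices. Let $X_I\subset[0,1)^m$ be the union of the values of $Q_J$ for which $\sg^{(j)}$ is bad for all $j\in I$. By \eqref{eq:worst} and \eqref{eq:chain},
\begin{equation}\label{eq:PI}
\bP(Q_J\subset X_I)\le C_0^J\,2^{1.01\beta n}\int_{X_I}W_n^\sg .
\end{equation}
If $x\in X_I$ and $j\in I$, then $y=\sg(x)$ satisfies
\begin{equation}\label{eq:event}
\big(T_{p_i}^{a_i(j\ell)}y_i\big)_{i}\in\mathcal B_j .
\end{equation}
This condition involves only the digits of $y_i$ in the window $[a_i(j\ell),a_i((j+1)\ell))$, whose length is at most $L_i=\lceil\ell/\log p_i\rceil$. For different $j$ the windows are disjoint. Under $\mu$, the conditions \eqref{eq:event} are therefore independent, and each has probability at most $2^{-\gamma\ell/10}$.

Choose residues $b_i$ modulo $2KL_i$, uniformly and independently, and let
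\[
S_i=\{a\in\N:\ a-b_i\bmod2KL_i\in[0,2L_i)\}.
\]
This set is periodic of density $1/K$. It contains any given window of length at most $L_i$ with probability at least $1/(2K)$. So for some choice of the $b_i$ there is $I'\subset I$, with $|I'|\ge(2K)^{-d}J/10$, such that for $j\in I'$ all $d$ windows lie in the respective sets $S_i$.

Apply Lemma~\ref{lem:delete}, with $\eps=\beta$, to the set of $y$ that satisfy \eqref{eq:event} for all $j\in I'$. There are finitely many choices of the $b_i$. Hence, with a constant $C_\ell$ independent of $J$ and $I$,
\[
\int_{X_I}W_n^\sg\le C_\ell\,2^{\beta n}\,2^{-\gamma(2K)^{-d}n/100}= C_\ell\,2^{\beta n-3\beta_0n}.
\]
Insert this into \eqref{eq:PI}, and sum over the at most $2^J$ sets $I$. The probability that $\sg^{(j)}$ is bad for at least $J/10$ regular indices is at most
\[
C_\ell\,(2C_0)^J\,2^{-0.99\beta_0\ell J}.
\]
If $\ell$ was chosen large enough, this is less than $1/2$ for large $J$.

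\subsubsection{Obtaining a contradiction}
By Lemma~\ref{lem:regular}, at most $J/20$ indices are irregular. So with probability at least $1/2$, at most $0.15J$ of the patches $\sg^{(j)}$ are bad. In that case, by \eqref{eq:worst},
\[
\prod_{j<J}Z_\ell(\sg^{(j)})\ge2^{-2\beta n/3}\,2^{-0.15\cdot1.01\beta n}\ge2^{-0.82\beta n}.
\]
Summing \eqref{eq:chain} over $Q$ gives $Z_n(\sg)\ge\frac12C_0^{-J}2^{-0.82\beta n}$. The patch $\sg$ was arbitrary, so letting $J\to\infty$ we find
\[
\beta\le0.82\beta+\frac{\log C_0}\ell .
\]
This is false for large $\ell$, and the proposition is proved. \qed

\subsection{Conclusion of the proof of Theorem \ref{thm:weights}}\label{ss:conclusion}

For $\theta\in[0,1]$, let $w_i^\theta=1-\theta+\theta w_i$. These are balanced weights, and $\min w_i\le w_i^\theta\le\max w_i$. So one integer $K$ satisfies \eqref{eq:K} for all $\theta$, and Proposition~\ref{prop:gap} holds for all $w^\theta$ with the same $\beta_0$.

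Directly from the definitions,
\[
|\beta(w^\theta)-\beta(w^{\theta'})|\le\sum_{i=1}^d\frac{\|\log w_i^\theta-\log w_i^{\theta'}\|_\infty}{\log p_i}.
\]
Thus $\theta\mapsto\beta(w^\theta)$ is continuous. It vanishes at $\theta=0$ and takes no value in $(0,\beta_0]$. Hence $\beta(w)=0$. \qed

\section{Generic points and the proof of Theorem \ref{thm:main}}

We shall often replace $p_i$ by a power $P_i=p_i^L$, and identify digits in base $P_i$ with words of length $L$ in base $p_i$. The $P_i$ are again pairwise multiplicatively independent, and a patch for the bases $p_i$ is also a patch for the bases $P_i$.

Since $\dist(T_p^jy,T_p^jy')\le p^j\dist(y,y')$, we have
\begin{equation}\label{eq:emp}
\rho\big(E_{p,a}(y),E_{p,a'}(y')\big)\ll_C1/a\qquad\text{if }\dist(y,y')\le Cp^{-a}\text{ and }|a-a'|\le C.
\end{equation}
For ergodic measures $\mu_i$ and a map $g$ into $\R^d$, we put
\[
\Delta_n(g,x)=\max_i\rho\big(E_{p_i,\lfloor n/\log p_i\rfloor}(g_i(x)),\mu_i\big).
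\]

\subsection{The lower bound on patches}

\begin{prop}\label{prop:errors}
Let $D_i\subset\{1,\dots,p_i-2\}$ be non-empty sets with $\kappa_D:=\sum_i(1-\log_{p_i}|D_i|)<m$, and let $\delta>0$. For a patch $\sg$, let $X_n$ be the set of $x\in[0,1)^m$ such that, for each $i$, at most $\delta a_i(n)$ of the first $a_i(n)$ digits of $\sg_i(x)$ lie outside $D_i$. Then $|X_n|\ge2^{-\kappa_Dn-o(n)}$, uniformly in $\sg$.
\end{prop}
\begin{proof}
For $0<\theta\le1/2$, consider the weights
\[
w_{i,\theta}=(1-\theta)\frac{p_i}{|D_i|}\mathbf 1_{D_i}+\theta ,
\]
and let $W_{n,\theta}$ be the corresponding function $W^\sg_n$. These weights are balanced. They are bounded by $p_i/|D_i|$, so they are supercritical.

We have $w_{i,\theta}\le2w_{i,1/2}$ on $D_i$, and $w_{i,\theta}=2\theta\, w_{i,1/2}$ off $D_i$. Fix $\theta$ small enough in terms of $\delta$. Then for large $n$ and $x\notin X_n$,
\[
W_{n,\theta}(x)\le2^{\sum_ia_i(n)}(2\theta)^{\delta\min_ia_i(n)}\,W_{n,1/2}(x)\le2^{-n}W_{n,1/2}(x).
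\]
Theorem~\ref{thm:weights}, applied to both tuples, gives $\int_{X_n}W_{n,\theta}\ge2^{-o(n)}-2^{-n+o(n)}$. It remains to note that $W_{n,\theta}\ll2^{\kappa_Dn}$ everywhere.
\end{proof}

\begin{prop}\label{prop:lower}
Let $\mu_i$ be ergodic with $\kappa<m$, and let $\eps>0$. If $n$ is large, then for every patch $\sg$ at least $2^{(m-\kappa-\eps)n}$ cubes of level $n$ in $[0,1)^m$ contain a point $x$ with $\Delta_n(\sg,x)<\eps$.
\end{prop}
\begin{proof}
Let $\delta>0$ be small and $L$ large. By the ergodic theorem, the Shannon--McMillan--Breiman theorem and \eqref{eq:emp}, there is a non-empty set $D_i$ of at least $p_i^{L(\dim\mu_i-\delta)}$ words of length $L$ such that $\rho(E_{p_i,L}(y),\mu_i)<\delta$ whenever the expansion of $y$ begins with a word of $D_i$. We may assume that all these words end in $01$, since overwriting two digits changes the count by a bounded factor and the empirical measures by $O(1/L)$. Thus $D_i\subset\{1,\dots,P_i-2\}$, and $\kappa_D\le\kappa+d\delta<m$ in the bases $P_i$.

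Apply Proposition~\ref{prop:errors} in these bases. The set $X_n$ meets at least $2^{(m-\kappa-d\delta)n-o(n)}$ cubes of level $n$. The measure $E_{p_i,Lb}(y)$ is the average of the measures $E_{p_i,L}(T_{P_i}^jy)$ over $0\le j<b$. By convexity of $\rho$, every $x\in X_n$ satisfies $\Delta_n(\sg,x)\le2\delta+O_L(1/n)$.
\end{proof}

\subsection{Transversal maps and the upper bound}

Let $g$ be transversal on a neighbourhood of the closure of a dyadic cube $Q_0$. Let $\sU$ be the compact set of its normalized gradient tuples on $\overline{Q_0}$.

\begin{lem}\label{lem:zoom}
There is $C$ such that for every $\ell$, and every cube $Q\subset Q_0$ of level $t\ge t(\ell)$, there are a patch $\sg$ and integers $b_i\ge 0$ with $|b_i-t/\log p_i|\le C$ such that
\[
|p_i^{b_i}g_i(x_Q+2^{-t}x)-\sg_i(x)|\le2^{-\ell}\qquad\text{for all }x\in[0,1]^m\text{ and all }i.
\]
\end{lem}
\begin{proof}
Choose $b_i$ so that $p_i^{b_i}2^{-t}|\nabla g_i(x_Q)|\in(1/p_i,1]$, and let $\sg_i$ be the Taylor polynomial of degree one. The estimate follows from the uniform continuity of $\nabla g_i$.
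\end{proof}

For a supercritical tuple of balanced weights, put $W_n^g(x)=\prod_iw_i^{(\lfloor n/\log p_i\rfloor)}(g_i(x))$. By Lemmas~\ref{lem:zoom} and~\ref{lem:dist}, for cubes $Q$ of level $t\ge t(\ell)$ we have
\[
\int_QW^g_{t+\ell}\ll\sup_\sg Z_\ell(\sg)\int_QW^g_t,
\]
with a constant independent of $\ell$. Iterate this, use Lemma~\ref{lem:delete}, and let $\ell\to\infty$. The result is
\begin{equation}\label{eq:C1upper}
\int_{Q_0}W_n^g\le2^{o(n)} .
\end{equation}

\begin{prop}\label{prop:upper}
Let $\mu_i$ be ergodic and let $\eps>0$. There is $\delta>0$ such that, for large $n$, at most $2^{(\max\{m-\kappa,0\}+\eps)n}$ cubes of level $n$ in $Q_0$ contain a point $x$ with $\Delta_n(g,x)<\delta$. The same holds uniformly for patches, with $Q_0=[0,1)^m$.
\end{prop}
\begin{proof}
Let $\theta>0$ be small and $L\ge1/\theta$ large. By the Shannon--McMillan--Breiman theorem, there is a set $D_i$ of at most $P_i^{\dim\mu_i+\theta}$ intervals of generation $L$ such that the interior $O_i$ of their union satisfies $\mu_i(O_i)>1-\theta$. To get the interior, add the two neighbours of each typical interval. We may also assume that $D_i$ contains the digits $0$ and $P_i-1$.

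If $\kappa_D\ge m$, add digits to the $D_i$ one at a time until $\kappa_D<m$. Each addition changes $\kappa_D$ by at most $1/L$. In all cases,
\[
\min\{\kappa,m\}-d\theta\le\kappa_D<m .
\]
The weights $w_i=\frac{P_i}{2|D_i|}\mathbf 1_{D_i}+\frac12$, in the bases $P_i$, are then balanced and supercritical.

Choose $\delta$ so that $\rho(\nu,\mu_i)<\delta$ implies $\nu(O_i)>1-\theta$. Let $n$ be large and $\Delta_n(g,x)<\delta$. Split the orbit of $g_i(x)$ into residue classes modulo $L$. For some $j_i\in\{1,\dots,L\}$, all but a proportion $3\theta$ of the first $\lfloor n/\log P_i\rfloor$ digits of $p_i^{j_i-L}g_i(x)$, in base $P_i$, lie in $D_i$. The map $\tilde g=(p_i^{j_i-L}g_i)_i$ therefore satisfies
\[
W_n^{\tilde g}(x)\gg2^{((1-3\theta)\kappa_D-d/L)n}.
\]
By Lemma~\ref{lem:dist}, the same holds throughout the cube of level $n$ containing $x$. There are $L^d$ possible maps $\tilde g$, and each satisfies \eqref{eq:C1upper}. So the number of cubes in question is at most $2^{(m-\kappa_D+O(\theta)+o(1))n}$.

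If $g$ is a patch, then each $\tilde g$ is a patch for the bases $P_i$. We then use the uniform bound of Lemma~\ref{lem:delete} in place of \eqref{eq:C1upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The set $\Omega$ is a countable union of dyadic cubes $Q_0$ whose closures lie in $\Omega$. If $g_i(x)$ is generic for $\mu_i$ for all $i$, then $\Delta_n(g,x)<\delta$ for all large $n$. The upper bound follows from Proposition~\ref{prop:upper} and the countable stability of Hausdorff dimension.

For the lower bound, assume that $\kappa<m$, and fix one such $Q_0$. For each $j\ge1$, choose $\ell_j\ge j$ such that Proposition~\ref{prop:lower} holds with $\eps=1/j$ and $n=\ell_j$. Choose levels $t_0<t_1<\cdots$ with $t_{r+1}-t_r=\ell_{j(r)}$. Here $t_0$ is large, and $j(r)\to\infty$ so slowly that
\[
t_r\ge t(\ell_{j(r)})\quad\text{for all }r,\qquad t_{r+1}/t_r\to1 .
\]

Select one cube of level $t_0$ in $Q_0$. Suppose that a cube $Q$ of level $t_r$ has been selected, and write $j=j(r)$. Apply Proposition~\ref{prop:lower} to the patch that Lemma~\ref{lem:zoom} associates with $Q$ and $\ell_j$. After rescaling, this gives $\lceil2^{(m-\kappa-1/j)\ell_j}\rceil$ subcubes of $Q$ of level $t_{r+1}$, which we select. Let $F$ be the set of limit points of nested sequences of selected cubes.

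Let $x\in F$. By \eqref{eq:emp}, the empirical measure of the orbit of $g_i(x)$ between the times $t_r/\log p_i$ and $t_{r+1}/\log p_i$ is within $O(1/j(r))$ of $\mu_i$. Since $j(r)\to\infty$ and $t_{r+1}/t_r\to1$, the point $g_i(x)$ is generic for $\mu_i$.

Finally, distribute a unit mass on $F$ by splitting the mass of each selected cube equally among its selected subcubes. A selected cube of level $t_r$ receives mass at most $2^{-(m-\kappa-o(1))t_r}$. As $t_{r+1}/t_r\to1$, every ball of radius $2^{-t}$ has mass at most $2^{-(m-\kappa-o(1))t}$. The mass distribution principle gives $\hdim F\ge m-\kappa$. \qed

\section{Digit frequencies and closed invariant sets}

In this section and the next, $m=1$ and $\sU=\{-1,1\}^d$.

\begin{proof}[Proof of Corollary \ref{cor:freq}]
If some $\pi_i$ is a point mass, the lower bound is trivial. Otherwise the Bernoulli measures with digit laws $\pi_i$ are non-atomic, so their generic points have digit frequencies $\pi_i$. The lower bound is then Theorem~\ref{thm:main} with $g_i(x)=x$.

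For the upper bound, let $s=\sum_iH(\pi_i)/\log p_i$, and let $\nu_i$ be the Bernoulli measure with digit law $(1-\theta)\pi_i+\theta/p_i$. Under the stated condition, Theorem~\ref{thm:CS} applies with $k=d-1$ for each $\theta\in(0,1)$. Given $\eps>0$, take $\theta$ small. For $x\in F$ and large $n$, the box of generation $n$ containing $(x,\dots,x)$ has $\prod_i\nu_i$-measure at least $2^{-(s+\eps)n}$. The boxes meeting the diagonal have total measure $\ll2^{-(d-1-\eps)n}$, and each meets it in an interval of length $\ll2^{-n}$. Hence $\hdim F\le s-(d-1)+2\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Let $\theta>0$ be small. For large $L$, choose $D_i\subset\{1,\dots,P_i-2\}$ with $\log_{P_i}|D_i|\in[s_i-2\theta,s_i-\theta]$. We work in the bases $P_i$. Take $\delta$ small, and then $\ell$ large. By Proposition~\ref{prop:errors}, for every patch the set $X_\ell$ meets at least $2^{(1-\kappa_D-\theta)\ell}$ intervals of level $\ell$.

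For $x$ in such an interval, the first $a_i(\ell)$ digits of $\sg_i(x)$ form a word from a set $\mathcal W_i$ that does not depend on the patch. Namely, $\mathcal W_i$ consists of the words, of the two possible lengths, whose interval is equal or close to that of a word with a proportion at most $\delta$ of digits outside $D_i$; here close means within a bounded number of intervals. If $\delta$ is small and $\ell$ is large, then $|\mathcal W_i|\le2^{(s_i-\theta/2)\ell}$.

Given the $g_i$, restrict them to an interval of level $\lceil\log R\rceil$ and rescale. After multiplying the $i$-th coordinate by $P_i^{b}$, for some $0\le b\le b(R)$, we have a patch. Iterating the selection of intervals of level $\ell$ produces a compact set of dimension at least $1-\kappa_D-\theta$.

For $x$ in this set, $g_i(x)$ lies in the closure of the set of points whose expansion is a prefix of length at most $b(R)$ followed by a concatenation of words of $\mathcal W_i$. Let $A_i$ be the closure of the union of the $T_{p_i}$-orbits of these points. Counting words gives $\hdim A_i\le s_i-\theta/2+O_L(1/\ell)\le s_i$. Since $\kappa_D\le\sum_i(1-s_i)+2d\theta$, the corollary follows on taking $\theta$ small.
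\end{proof}

\section{Integers with restricted digits}

Let $A_i=\lceil\log_{p_i}N\rceil$ and $\sg_i(x)=Nx/p_i^{A_i}$. The slope of $\sg_i$ lies in $(1/p_i,1]$, so $\sg$ is a patch. Moreover,
\[
E_{p_i}(n;N)=E_{p_i,A_i}(\sg_i(n/N)).
\]

\begin{proof}[Proof of Theorem \ref{thm:integers}]
Let $\ell=\lfloor\log N\rfloor$. Each interval of level $\ell$ in $[0,1)$ contains one or two of the points $n/N$. By \eqref{eq:emp}, if $x$ and $n/N$ lie in the same such interval, then
\[
\Delta_\ell(\sg,x)=\max_i\rho\big(E_{p_i}(n;N),\mu_i\big)+O(1/\ell).
\]
The two claims now follow from Propositions~\ref{prop:lower} and~\ref{prop:upper}, which are uniform in the patch.
\end{proof}

The upper bounds in the remaining corollaries come directly from Theorem~\ref{thm:CS}. Let $\pi_i$ be positive probability vectors with $\sum_i\log_{p_i}(1/\|\pi_i\|_\infty)>d-1$. Write $\pi_i[n]$ for the product of the probabilities of the $A_i$ digits of $n$ in base $p_i$. The boxes $\prod_i[n/p_i^{A_i},(n+1)/p_i^{A_i})$, for $0\le n<N$, are disjoint and lie within $O(1/N)$ of the line $\sg(\R)$. Therefore
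\begin{equation}\label{eq:count}
\sum_{0\le n<N}\ \prod_{i=1}^d\pi_i[n]\le N^{-(d-1)+o(1)} .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:graham}]
For $d=1$ the proof below reduces to counting digits in one base, so let $d\ge2$. By Legendre's formula, the exponent of $p_i$ in $\binom{2n}n$ is
\[
v_i(n)=\big|\{j\ge1:\{n/p_i^j\}\ge1/2\}\big|=A_i\cdot E_{p_i}(n;N)\big([1/2,1)\big).
\]
Let $D_i=\{0,\dots,(p_i-1)/2\}$, and let $\mu_i$ be the Bernoulli measure with digits uniform on $D_i$. The total codimension of these measures is the number $\kappa$ in the statement.

The measure $\mu_i$ is non-atomic and supported in $[0,1/2]$, so it gives no mass to the closed arc $[1/2,1]$. Given $\eps>0$, there is thus $\delta>0$ such that $\rho(E_{p_i}(n;N),\mu_i)<\delta$ implies $v_i(n)\le\eps A_i/(2d)$. By Theorem~\ref{thm:integers}, at least $N^{1-\kappa-o(1)}$ integers $n<N$ satisfy $[\binom{2n}n]_S\le N^\eps$. This holds for each fixed $\eps$, and hence for any $\eps(N)$ that tends to zero slowly enough.

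Conversely, let $\eps(N)\to0$ and $[\binom{2n}n]_S\le N^{\eps(N)}$. Each digit of $n$ outside $D_i$ contributes to $v_i(n)$, so there are $o(\log N)$ such digits. For small $\theta>0$, take $\pi_i=(1-\theta)\mathbf 1_{D_i}/|D_i|+\theta/p_i$. Then $\prod_i\pi_i[n]\ge N^{-(d-\kappa)-O(\theta)-o(1)}$. By \eqref{eq:count}, there are at most $N^{1-\kappa+O(\theta)+o(1)}$ such $n$.

Since the count is a positive power of $N$, some of these $n$ exceed $N^{(1-\kappa)/2}$, and they satisfy $[\binom{2n}n]_S=n^{o(1)}$. Finally, for $S=\{3,5,7\}$ we have $1-\kappa=\log_32+\log_53+\log_74-2=0.0259\ldots$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sums}]
Let $\theta=0.19\ldots$ be the minimizer. Let $\pi_1$ and $\pi_2$ be the probability vectors proportional to $(1,e^\theta)$ and $(1,e^{-\theta},e^{-2\theta})$, in the bases $2$ and $3$. The vanishing of the derivative at $\theta$ says that their means $m_1,m_2$ satisfy $m_1/\log2=m_2/\log3$. It follows that
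\[
\frac{H(\pi_1)}{\log2}+\frac{H(\pi_2)}{\log3}-1=c .
\]
Theorem~\ref{thm:integers}, applied to the two Bernoulli measures, gives the lower bound.

For the upper bound, $\|\pi_1\|_\infty<0.56$ and $\|\pi_2\|_\infty<0.41$, so \eqref{eq:count} applies. Since
\[
\pi_1[n]\,\pi_2[n]\asymp e^{\theta(\sigma_2(n)-\sigma_3(n))}N^{-1-c},
\]
at most $N^{c+o(1)}$ integers $n<N$ satisfy $|\sigma_2(n)-\sigma_3(n)|\le\eps(N)\log N$.
\end{proof}

\end{document}
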